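\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm, a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ge}{\epsilon}
\newcommand{\GO}{\Omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title{Determination of three-dimensional shapes by the spectrum of the Neumann--Poincar\'e operator}
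\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse spectral problem for the Neumann--Poincar\'e operator is studied in three dimensions. We prove that there is an open set of real analytic, centrally symmetric bodies of revolution each of which is determined by its spectrum, up to similarity, among all smooth domains. This set contains every spheroid of small nonzero eccentricity. The competing domain is not assumed to be symmetric, analytic, or close to the given one. We also exhibit two non-similar open sets, bounded by spheres, which have the same spectrum.
\end{abstract}

\section{Introduction}

Let $\GO \subset \R^3$ be a bounded open set with smooth ($C^\infty$) boundary and outer normal $n$, and let $\Gamma(x)=-1/(4\pi|x|)$. The single layer potential and the Neumann--Poincar\'e (NP) operator are
$$
\Scal[\varphi](x)=\int_{\p\GO}\Gamma(x-y)\varphi(y)\,dS_y, \qquad
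\Kcal^*[\varphi](x)=\int_{\p\GO}\p_{n_x}\Gamma(x-y)\varphi(y)\,dS_y .
$$
The operator $\Kcal^*$ is compact on $H^{-1/2}(\p\GO)$ and self-adjoint for the inner product defined by $-\Scal$ (see \cite{KPS}). By the NP spectrum of $\GO$ we mean the list of its nonzero eigenvalues, counted with multiplicities. These numbers determine the permittivities at which a particle of shape $\GO$ has a plasmon resonance. Similar sets have the same NP spectrum, and the inverse problem asks whether the converse holds.

In the plane it does not: Ammari and Colbrook \cite{AC} found isospectral analytic convex domains, arbitrarily close to the disk, which are not related by M\"obius transformations. In three dimensions the ball is determined by its spectrum. This follows from the Weyl law of Miyanishi \cite{Miy}, and also from the isoperimetric inequality of Colbrook and Sadeghi \cite{CS}. Both arguments use an extremal property of the ball. Numerical reconstruction from finitely many eigenvalues was studied in \cite{ACLZ}. We are not aware of an earlier uniqueness theorem for an infinite-dimensional class of shapes. The purpose of this paper is to prove one, with no restriction on the competing domain beyond smoothness.

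To describe the class, put $\|f\|_b=\sum_k e^{b|k|}|\hat f(k)|$ for $b>0$ and a $2\pi$-periodic function $f$. Let $\Acal_b$ be the Banach space of real, even, $\pi$-periodic functions $h$ with $\|h\|_b<\infty$. Write $\vartheta$ for the angle between $x$ and the $x_3$-axis, and let
$$
D_h=\{x \mid |x|<1+h(\vartheta)\}.
$$
For small $h$ this is a real analytic, centrally symmetric body of revolution. Given $\eta>0$, set
\beq
\Mcal=\{ s(\cos^2\vartheta+q) \mid 0<|s|<\eta,\ q\in\Acal_b,\ \|q\|_b<\eta \}.
\eeq
This is an open subset of $\Acal_b$. It contains a profile for each prolate or oblate spheroid of small nonzero eccentricity.

The main result is the following.

\begin{theorem}\label{thm:main}
For every $b>0$ there is $\eta>0$ with the following property. If $h\in\Mcal$, and $\GO\subset\R^3$ is any bounded open set with smooth boundary having the same NP spectrum as $D_h$, then $\GO$ is similar to $D_h$.
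\end{theorem}

It may help to compare this with the Laplacian. The theorems of Zelditch \cite{Zel} on analytic surfaces of revolution, and of De Simoi, Kaloshin and Wei \cite{DKW} on nearly circular domains, assume that the competitor has the same symmetry. Determination among all smooth planar domains has been proved for special shapes, such as the ovals of Watanabe \cite{Wat} and the nearly circular ellipses of Hezari and Zelditch \cite{HZ}.

Our starting point is the work of Ando, Kang, Miyanishi and Putinar \cite{AKMP}. They obtain generic simplicity of NP eigenvalues by showing that the densities in Grieser's variational formula \cite{Gri} cannot all coincide on an eigenspace. We prove that these densities, summed over suitable clusters of eigenvalues, form a basis. This allows us to express the gradient of the sum of the three dipole eigenvalues through the gradients of the cluster sums, with small coefficients. The dipole sum is strictly convex transversally to the ellipsoids, and uniqueness follows by a Lagrange multiplier argument.

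The main difficulty is that eigenvalues with different angular momenta can be arbitrarily close or equal, and a non-symmetric competitor couples them. We therefore keep such eigenvalues together in one cluster, and show that in an analytic norm the axisymmetric eigenfunction dominates its cluster.

Several ideas are borrowed. The use of squares of eigenfunctions as a basis goes back to Borg \cite{Borg}. The trace identity for the Newtonian potential is the one underlying \cite{KM} and \cite{CS}. Second order stability for nearly spherical sets follows the pattern of Fuglede \cite{Fug}. We also use Weinstein's averaging \cite{Wei} and estimates in the manner of Davis--Kahan \cite{DK} and Combes--Thomas \cite{CT}.

Our second result shows that some hypothesis on the given body is needed.

\begin{theorem}\label{thm:pair}
The sets $\{|x|<1\}\cup\{2<|x|<6\}$ and $\{|x|<1\}\cup\{3<|x|<6\}$ in $\R^3$ have the same NP spectrum.
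\end{theorem}

In section \ref{sec:two} we deduce Theorem \ref{thm:main} from Proposition \ref{prop:key}, which is proved in section \ref{sec:three}. Section \ref{sec:four} contains the proof of Theorem \ref{thm:pair}. Some open questions are collected at the end.

\section{Proof of Theorem \ref{thm:main}}\label{sec:two}

Throughout, $h=s(\cos^2\vartheta+q)\in\Mcal$, $D=D_h$ and $\Ge=|s|<\eta$. Positive constants $C,c$ depend only on $b$, and $o(1)$ denotes a quantity which tends to zero uniformly as $\eta\to0$. We write $B$ for the unit ball, $\Sp$ for the unit sphere and $\omega=x/|x|$. For any small function $f$ on $\Sp$ we put $D_f=\{|x|<1+f(\omega)\}$.

Let $\Ecal$ be the completion of $C_0^\infty(\R^3)$ for the inner product $\la u,v\ra=\int\nabla u\cdot\nabla\bar v$, and define $T_\GO$ on $\Ecal$ by
$$
\la T_\GO u,v\ra=\int_\GO\nabla u\cdot\nabla\bar v .
$$
This operator equals $1$ on functions vanishing outside $\GO$, and $0$ on functions vanishing in $\GO$. The orthogonal complement of these consists of the single layer potentials, and $T_\GO\Scal[\varphi]=\Scal[(\frac12-\Kcal^*)\varphi]$ by the jump formula. So, apart from $0,\frac12,1$, the spectrum of $T_\GO$ consists of the numbers $\tau=\frac12-\lambda$ with $\lambda$ in the NP spectrum, and multiplicities agree. For $B$ these are $l/(2l+1)$, with multiplicity $2l+1$.

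For a bi-Lipschitz map $\Phi$ let $A[\Phi]=\det(\nabla\Phi)\,(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}$. Suppose $\Phi=\mathrm{id}+V$, with $V$ compactly supported and $\|\nabla V\|_\infty$ small. Let $F$ and $F_D$ be the operators on $\Ecal$ given by the integrals of $(A[\Phi]-I)\nabla u\cdot\nabla\bar v$ over $\R^3$ and over $D$. By a change of variables, $T_{\Phi(D)}$ is unitarily equivalent to
\beq\label{Tprime}
T'=(I+F)^{-1/2}(T_D+F_D)(I+F)^{-1/2}.
\eeq

For a normalized eigenfunction $u$ of $T_D$ with eigenvalue $\tau\in(0,1)$, let
$$
I_u=|\nabla_\p u|^2-\frac{1-\tau}{\tau}\,\big|\p_nu|_-\big|^2 \quad\text{on }\p D,
$$
where $\nabla_\p$ is the tangential gradient and $-$ denotes the limit from inside. Off $\p D$, the part of $(A[\Phi]-I)\nabla u\cdot\nabla\bar u$ which is linear in $V$ is the divergence of $|\nabla u|^2V-2\,\mathrm{Re}\,((V\cdot\nabla u)\nabla\bar u)$. Using $(1-\tau)\p_nu|_-=-\tau\p_nu|_+$, we obtain
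\beq\label{Had}
\la(F_D-\tau F)u,u\ra=\int_{\p D}(V\cdot n)I_u\,dS+O\big(\|\nabla u\|_\infty^2\|\nabla V\|_2^2\big).
\eeq
The integral is the first variation of $\tau$, as in \cite{Gri}. On the ball, the eigenfunction belonging to the spherical harmonic $Y_{lm}$ has $I_u=\Delta_\Sp|Y_{lm}|^2/(4l+2)$, and so
\beq\label{split}
\int_\Sp\omega_3^2\,I_u\,dS=-\frac{2}{2l+1}\cdot\frac{l(l+1)-3m^2}{(2l-1)(2l+3)}.
\eeq

By a cluster we mean the set $\Ccal$ of all eigenvalues of $T_D$ in some interval, counted with multiplicities. We write $I_\Ccal$ for the sum of $I_u$ over an orthonormal basis of the corresponding eigenfunctions. The three lowest nonzero eigenvalues form a cluster near $1/3$, whose density we denote by $I_*$.

The following proposition is proved in the next section.

\begin{proposition}\label{prop:key}
If $\eta$ is small, there are clusters $\Ccal_l$ $(l\ge1)$ and numbers $c_l$ $(l\ge0)$ such that:
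\begin{itemize}
\item[{\rm (i)}] $\Ccal_l$ has at most $Cl^2$ elements and diameter at most $C\Ge$. Its distance from the rest of the spectrum of $T_D$ is at least $c\Ge l^{-6}$. Its normalized eigenfunctions satisfy $\|\nabla u\|_\infty\le Cl^C$.
\item[{\rm (ii)}] $I_*=c_0+\sum_{l\ge1}c_lI_{\Ccal_l}$ uniformly on $\p D$, and $|c_l|\le C\eta\Ge\, e^{-cl}$.
\end{itemize}
\end{proposition}

We first show that a competitor must be close to the ball.

\begin{lemma}\label{lem:global}
Let $\GO$ have the same NP spectrum as $D$. Translate and dilate $\GO$ so that it has the volume of $D$ and barycenter $0$. Then, after any rotation about $0$, we have $\GO=D_{h+a}$ with $a\in C^\infty(\Sp)$ and $\|a\|_{C^1}=o(1)$.
\end{lemma}

\begin{proof}
The multiplicities of $\frac12$ and $-\frac12$ are the numbers of components of $\GO$ and of bounded components of its complement. Hence $\p\GO$ is connected. Let $\lambda_j^+$ and $-\lambda_j^-$ be the positive and negative NP eigenvalues, ordered by decreasing modulus, with $\lambda_j^-=0$ once the latter are exhausted. The Weyl law of \cite{MR} states that
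$$
\lim_{j\to\infty}j(\lambda_j^\pm)^2=\frac1{128\pi^2}\int_{\p\GO}\int_0^{2\pi}(\kappa_1\cos^2t+\kappa_2\sin^2t)_\pm^2\,dt\,dS,
$$
where the principal curvatures $\kappa_i$ are positive on spheres. Since $D$ is convex, the limit for the minus sign is zero. So $\kappa_1,\kappa_2\ge0$ on $\p\GO$, and $\GO$ is convex.

For the plus sign the inner integral is now $2\pi(\kappa_1\kappa_2+\frac38(\kappa_1-\kappa_2)^2)$. By the Gauss--Bonnet theorem, $\int(\kappa_1-\kappa_2)^2dS$ has the same value for $\GO$ and $D$, which is $O(\Ge^2)$. By \cite[Theorem 1.1]{DM}, a closed connected surface of area $4\pi$ with $\|\kappa_1-\kappa_2\|_{L^2}$ small has a parametrization within $C\|\kappa_1-\kappa_2\|_{L^2}$ of a translate of the identity in $W^{2,2}(\Sp)$, hence also in $C^0$. Thus the normalized $\GO$ lies between the balls of radii $1\pm C\Ge$ about $0$. By convexity its radial function has gradient $O(\sqrt\Ge)$.
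\end{proof}

To fix the rotation we attach a matrix to each $\GO$ that is $C^1$-close to $B$. By the min-max principle, the three lowest nonzero eigenvalues of $T_\GO$ lie near $1/3$, and the remaining nonzero spectrum lies above $0.39$. Define $\mathsf T$ on the space $\nabla H^1(\GO)\subset L^2(\GO)^3$ by $\mathsf T(\nabla u|_\GO)=\nabla T_\GO u|_\GO$ for $u\in\Ecal$. It is unitarily equivalent to the restriction of $T_\GO$ to the orthogonal complement of its kernel. For the constant fields $e_1,e_2,e_3$ put
$$
\mathsf G(\tau)=\big(\la(\tau-\mathsf T)^{-1}e_i,e_k\ra_{L^2(\GO)}\big)_{i,k}, \qquad
\mathsf G_n=\frac1{2\pi i}\oint_{|\tau-\frac13|=\frac1{30}}\tau^n\mathsf G(\tau)\,d\tau,
$$
and
$$
\Lambda(\GO)=\mathsf G_0^{-1/2}\mathsf G_1\mathsf G_0^{-1/2}.
$$
Here $\mathsf G_0$ is close to $|B|I$, as the expansion in the next proof shows. If $\Pi$ is the spectral projection of $\mathsf T$ for its three lowest eigenvalues, then $\Lambda(\GO)$ is the matrix of $\mathsf T$ in the orthonormalized basis $\Pi e_i$. So it has these three eigenvalues. Moreover $\Lambda(R\GO)=R\Lambda(\GO)R^T$ for $R\in O(3)$. \emph{In Lemma \ref{lem:global} we may therefore choose the rotation so that $\Lambda(\GO)=\Lambda(D)$, and we do so from now on.}

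Let $U_\GO=\Gamma*1_\GO$, and let $\Pi_0$ be the orthogonal projection onto constant fields. We have $\mathsf Te_i=\nabla\p_iU_\GO$ and $\Delta U_\GO=1$ in $\GO$, so $\tr\Pi_0\mathsf T=1$. Hence
$$
1-\tr\Lambda(\GO)=\tr\big((\Pi_0-\Pi)(\mathsf T-0.37)\big)\ge0.02\,\|\Pi_0-\Pi\|_{HS}^2 .
$$
Since $[\mathsf T,\Pi_0]=[\mathsf T,\Pi_0-\Pi]$, this gives
\beq\label{KyFan}
1-\tr\Lambda(\GO)\ge c\min_{Z\in\R^{3\times3}}\int_\GO|\nabla^2U_\GO-Z|^2 .
\eeq
For an ellipsoid near $B$ the Hessian $\nabla^2U_\GO$ is constant in $\GO$, so $\Pi=\Pi_0$ and $\tr\Lambda=1$. Such an ellipsoid maximizes $\tr\Lambda$. In particular,
\beq\label{ellipsoid}
I_*=0 \quad\text{if $D$ is a spheroid near $B$}.
\eeq

We use the notation
$$
\delta=\|a\|_{H^{1/2}(\Sp)}, \qquad \ell_a(f)=\int_{\p D}f\,a(\omega)\,\omega\cdot n\,dS .
$$
Equality of volumes and of barycenters gives
\beq\label{low}
|\ell_a(1)|\le C\delta^2, \qquad \|a_0\|_{L^2}+\|a_1\|_{L^2}=o(1)\delta,
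\eeq
where $a_l$ is the component of $a$ of degree $l$.

Extend $a$ to $\tilde a$ on $\R^3$ by mollifying at the scale $||x|-1|$ and multiplying by a cutoff $\chi(|x|)$, where $\chi\in C_0^\infty(\frac12,\frac32)$ and $\chi(1)=1$. This usual extension is linear and satisfies
\beq\label{ext}
\|\tilde a\|_{W^{1,\infty}}\le C\|a\|_{C^1}, \qquad \|\tilde a\|_{H^1}\le C\delta .
\eeq
The map $\Phi_{h,a}(x)=x+(\chi(|x|)h(\omega)+\tilde a(x))\,\omega$ takes $B$ onto $D_{h+a}$.

The next lemma expresses the convexity mentioned in the introduction.

\begin{lemma}\label{lem:convex}
If $\eta$ is small, then $\delta^2\le C|\ell_a(I_*)|$.
\end{lemma}

\begin{proof}
For $|\tau-\frac13|=\frac1{30}$ let $\gamma=(1_B-\tau)A[\Phi_{h,0}]$ and $\gamma'=(1_B-\tau)A[\Phi_{h,a}]$. The operators on $\Ecal$ defined by these coefficients are within $o(1)$ of the invertible operator $T_B-\tau$. Let $u_i$ solve $\dv(\gamma\nabla u_i)=0$ with $u_i-x_i\in\Ecal$, and define $u_i'$ likewise with $\gamma'$.

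Before the change of variables, the gradient of $u_i$ in $D$ is $\tau(\tau-\mathsf T)^{-1}e_i$. The integral of this gradient determines the dipole term of $u_i$ at infinity, which $\Phi_{h,0}$ does not alter. So $\tau\mathsf G_{ik}=\int(\gamma+\tau I)\nabla u_i\cdot e_k$, and similarly for the matrix $\mathsf G'$ of $D_{h+a}$. Testing each equation with the decaying part of the other solution yields
\beq\label{Gdiff}
\tau(\mathsf G'-\mathsf G)_{ik}=\int(\gamma'-\gamma)\nabla u_i\cdot\nabla u_k+\int(\gamma'-\gamma)\nabla u_i\cdot\nabla w_k .
\eeq
Here $w_k=u_k'-u_k\in\Ecal$ solves $\dv(\gamma'\nabla w_k)=-\dv((\gamma'-\gamma)\nabla u_k)$.

By Schauder estimates, the $u_i$ are bounded in $C^{1,1/2}$ on each side of $\Sp$. As $h\to0$ they converge in energy, so $\nabla u_i$ converges uniformly to its value for $h=0$. Now expand $\gamma'-\gamma$ to second order in $\nabla(\tilde a\omega)$. By \eqref{ext}, the cubic remainder has $L^1$ norm $o(1)\delta^2$. In the terms of \eqref{Gdiff} which are quadratic in $a$, we may replace $h$ by $0$, and the solution operator of $\gamma'$ by that of the ball, at the cost of $o(1)\delta^2$. In the linear term, replacing $h$ by $0$ costs $o(1)\delta$. Since $\Lambda$ is a smooth function of $\mathsf G_0$ and $\mathsf G_1$, we obtain
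\beq\label{expand}
\Lambda(D_{h+a})-\Lambda(D_h)=\Lambda_h'(a)+Q(a)+o(1)\delta^2, \qquad \Lambda_h'(a)=\Lambda_0'(a)+o(1)\delta .
\eeq
Here $\Lambda_h'$ is the first variation at $D_h$, and $Q(a)=O(\delta^2)$ is the second order term at the ball. By \eqref{Had}, $\tr\Lambda_h'(a)=\ell_a(I_*)$.

The map $\Lambda_0'$ is $O(3)$-equivariant and vanishes on constants. By Schur's lemma it depends only on $a_2$, and by \eqref{split} with $l=1$ it is injective on harmonics of degree two. The left side of \eqref{expand} is zero, so $\|a_2\|_{L^2}=o(1)\delta$. Together with \eqref{low} this gives
$$
\delta^2\le C\sum_{l\ge3}l\|a_l\|_{L^2}^2 .
$$

To estimate $Q$, apply \eqref{KyFan} to $D_{ta}$ and let $t\to0$. On compact subsets of $B$ we have $\nabla^2U_{D_{ta}}=\frac13I+t\nabla^2\Scal_{\Sp}[a]+O(t^2)$, and $\Scal_\Sp[a_l]=-|x|^la_l/(2l+1)$ in $B$. Hence
$$
-\tr Q(a)\ge c\sum_{l\ge3}\int_B|\nabla^2\Scal_\Sp[a_l]|^2=c\sum_{l\ge3}\frac{l(l-1)}{2l+1}\|a_l\|_{L^2}^2\ge c\delta^2 .
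$$
Taking the trace in \eqref{expand} completes the proof.
\end{proof}

In the next lemma the perturbation may be much larger than the gap around the cluster. Isospectrality takes the place of perturbation theory.

\begin{lemma}\label{lem:cluster}
For every $l\ge1$ we have $|\ell_a(I_{\Ccal_l})|\le Cl^C\Ge^{-1}\delta^2$.
\end{lemma}

\begin{proof}
Use \eqref{Tprime} with $\mathrm{id}+V=\Phi_{h,a}\circ\Phi_{h,0}^{-1}$. Then $V=a(\omega)\omega$ on $\p D$, $\|\nabla V\|_\infty=o(1)$ and $\|\nabla V\|_2\le C\delta$. Let $u_j$ be orthonormal eigenfunctions for the eigenvalues $\tau_j\in\Ccal_l$. The vectors $Fu_j$ and $F_Du_j$ have norm at most $Cl^C\delta$. So does $v_j-u_j$, where $v_j=(I+F)^{-1/2}u_j$. Put
$$
r_j=(T'-\tau_j)u_j=(I+F)^{-1/2}(T_D-\tau_j+F_D-\tau_jF)v_j .
$$
Since $(T_D-\tau_j)u_j=0$, it follows from \eqref{Had} that
\beq\label{res}
\|r_j\|\le Cl^C\delta, \qquad \la r_j,u_j\ra=\ell_a(I_{u_j})+O(l^C\delta^2).
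\eeq

Let $w$ be the diameter of $\Ccal_l$ and $g$ its distance from the rest of the spectrum. Let $\Pi$ and $\Pi'$ now denote the spectral projections of $T_D$ and $T'$ for $\Ccal_l$. By isospectrality they have the same rank, $\tr\Pi T_D=\tr\Pi'T'$, and $g$ is also the gap for $T'$. For a fixed $\tau_*\in\Ccal_l$ we thus have
$$
\sum_j\la r_j,u_j\ra=\sum_j\la(T'-\tau_*)(I-\Pi')u_j,u_j\ra-\tr\big((I-\Pi)\Pi'(T'-\tau_*)\big).
$$
On the rest of the spectrum, $|\tau-\tau_*|\le(1+w/g)g^{-1}|\tau-\tau_j|^2$. So the first sum on the right is bounded by $(1+w/g)g^{-1}\sum\|r_j\|^2$. The last term is bounded by
$$
w\tr\big((I-\Pi)\Pi'\big)=w\sum_j\|(I-\Pi')u_j\|^2\le wg^{-2}\sum_j\|r_j\|^2 .
$$
The lemma follows from \eqref{res} and Proposition \ref{prop:key} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize $\GO=D_{h+a}$ as above. By Lemma \ref{lem:convex}, Proposition \ref{prop:key} (ii), \eqref{low} and Lemma \ref{lem:cluster},
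$$
\delta^2\le C|\ell_a(I_*)|\le C\eta\Ge\Big(\delta^2+\sum_{l\ge1}e^{-cl}l^C\Ge^{-1}\delta^2\Big)\le C\eta\,\delta^2 .
$$
If $\eta$ is small this forces $\delta=0$, that is, $\GO=D$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:three}

On $\Sp$ we use the colatitude $\phi$, the longitude $\theta$, and the angular momentum operators $L_1$, $L_2$, $L_3=-i\p_\theta$. A function is in mode $m$ if $L_3f=mf$. Put $\la j\ra=j+1$ and $N=(-\Delta_\Sp+\frac14)^{1/2}$, so that $NY_{jm}=(j+\frac12)Y_{jm}$.

We parametrize $\p D$ by the map $X_h:\Sp\to\p D$ which preserves $\theta$ and is determined by
$$
\phi=\beta\int_0^\vartheta\Big(1-\frac{h'(t)\cot t}{1+h(t)}\Big)dt .
$$
The constant $\beta=1+O(\Ge)$ is chosen so that $\phi=\pi$ when $\vartheta=\pi$. Equivalently, $d\phi$ is $\beta\kappa_2$ times the arc length element of the meridian, where $\kappa_1,\kappa_2$ are the principal curvatures along meridians and parallels. The function $\phi-\vartheta$ is odd, $\pi$-periodic and holomorphic in a fixed strip. Hence $X_h-\mathrm{id}$ extends holomorphically to a fixed complex neighborhood of $\Sp$, is $O(\|h\|_b)$ there, and depends holomorphically on $h$. We identify functions on $\p D$ and on $\Sp$ through $X_h$, and write $J$ for its Jacobian.

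Let $\Kcal$ be the $L^2(\p D)$-adjoint of $\Kcal^*$. On $L^2(\Sp)$ define
$$
\mathsf S=-J^{1/2}\Scal J^{-1/2}, \qquad \mathsf K=J^{1/2}\Kcal J^{-1/2}, \qquad M=2\mathsf S^{-1}\mathsf K,
$$
and
$$
P=\frac1{2\beta}M^{-1/2}\mathsf S^{-1}M^{-1/2}=N+W .
$$
For $h=0$ we have $\mathsf S=(2N)^{-1}$, $\mathsf K=(4N)^{-1}$, $M=I$ and $W=0$. By Plemelj's identity $\Kcal\Scal=\Scal\Kcal^*$, the operators $M$ and $P$ are self-adjoint.

Suppose that $P\psi=\mu\psi$ with $\|\psi\|_{L^2}=1$, and put $E=\beta\mu$ and $f^\pm=J^{-1/2}M^{\pm1/2}\psi$. Then $\Kcal f^-=(4E)^{-1}f^-$ and $(-\Scal)^{-1}f^-=2Ef^+$. So the single layer potential with boundary value $f^-$ is an eigenfunction of $T_D$ with $\tau=\frac12-\frac1{4E}$. Its energy is $2E$, and its interior normal derivative is $2E\tau f^+$. For its normalization $u$ we get
\beq\label{H}
2E\,I_u=\Hcal_\psi:=|\nabla_\p f^-|^2-(E^2-\tfrac14)|f^+|^2 .
\eeq
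Orthogonal functions $\psi$ give orthogonal functions $u$.

Let $\Psi^\nu$ be the Fr\'echet space of classical pseudodifferential operators of order $\nu$ on $\Sp$. We use the following standard facts.
\begin{itemize}
\item A kernel which is $|x-y|^{-1}$ times a smooth function in polar coordinates around the diagonal defines an element of $\Psi^{-1}$, continuously in that function (see \cite[Chapter 7]{Tay}).
\item The invertible elements of $\Psi^0$ form an open set on which inversion is continuous \cite{Bea}. Hence the inverse and the square root are holomorphic near $I$.
\item The maps $Z\mapsto e^{itN}Ze^{-itN}$, $|t|\le2\pi$, are equicontinuous on $\Psi^\nu$ and act on principal symbols by the geodesic flow (Egorov's theorem; see \cite{Wei}).
\end{itemize}

Fix a small tubular neighborhood of $SO(3)$ in $SO(3,\mathbb C)$. Let $\Ocal^\nu$ be the space of $Z\in\Psi^\nu$ with the following two properties. First, $Z$ commutes with rotations about the $x_3$-axis and with reflections in planes containing it. Second, $R\mapsto RZR^{-1}$ extends holomorphically from $SO(3)$ to this neighborhood, with values in $\Psi^\nu$. We give $\Ocal^\nu$ the topology of locally uniform convergence of the extensions. We write $Z=O(t)$ if $Z/t$ stays in a bounded set.

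\begin{lemma}\label{lem:normal}
The maps $h\mapsto W\in\Ocal^1$ and $h\mapsto J^{-1/2}M^{\pm1/2}\in\Ocal^0$ are bounded and holomorphic on a ball about $0$ in the complexification of $\Acal_b$. The principal symbol of $W$ vanishes where $\xi_\theta=0$. For $h\in\Mcal$,
\beq\label{twist}
W=3sL_3^2N^{-1}+W_0+W_1, \qquad W_0=O(\Ge)\text{ in }\Ocal^0, \quad W_1=O(\eta\Ge)\text{ in }\Ocal^1 .
\eeq
\end{lemma}

\begin{proof}
The kernels of $\mathsf S$ and $\mathsf K$ make sense for every complex embedding $X$ near the identity in $C^\infty(\Sp;\mathbb C^3)$, if lengths are computed with the bilinear scalar product. By the first fact above they define holomorphic maps of $X$ into $\Psi^{-1}$. Conjugation by $R\in SO(3)$ replaces $X_h$ by $RX_hR^{-1}$. The latter is holomorphic in $(h,R)$. For small $h$ it ranges in a relatively compact set of embeddings close to the identity. The first assertion now follows from the second fact.

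Let $\xi_1,\xi_2$ be the components of a covector on $\p D$ along the meridian and the parallel. The principal symbols of $\mathsf S$ and $\mathsf K$ are $\frac12(\xi_1^2+\xi_2^2)^{-1/2}$ and $\frac14(\kappa_2\xi_1^2+\kappa_1\xi_2^2)(\xi_1^2+\xi_2^2)^{-3/2}$ (see \cite{Miy,MR}). We have $\xi_1=\beta\kappa_2\xi_\phi$ and $\xi_2=\xi_\theta/r$, where $r$ is the distance to the axis. So the principal symbol of $P$ is
$$
\frac{(\xi_\phi^2+\xi_\theta^2/\varrho^2)^{3/2}}{\xi_\phi^2+(\kappa_1/\kappa_2)\xi_\theta^2/\varrho^2}, \qquad \varrho=\beta\kappa_2r .
$$
It agrees with the symbol $|\xi|$ of $N$ where $\xi_\theta=0$. Over the poles this holds by continuity.

For $h=s\cos^2\vartheta$ we find, modulo $O(s^2)$,
$$
\beta=1-s, \qquad \kappa_1/\kappa_2=1-2s\sin^2\phi, \qquad \varrho=(1-s\sin^2\phi)\sin\phi .
$$
The symbol is then $(|\xi|^2+2s\xi_\theta^2)^{3/2}/|\xi|^2=|\xi|+3s\xi_\theta^2/|\xi|$, to the same order. Thus the derivative of $W$ at $0$ in the direction $\cos^2\vartheta$ differs from $3L_3^2N^{-1}$ by an operator of order zero. This operator lies in $\Ocal^0$, because the order one symbols of its conjugates vanish for real $R$, hence for complex $R$. Taylor's formula and Cauchy's estimates give \eqref{twist}.
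\end{proof}

For $Z\in\Ocal^\nu$ write $Z_{jk}(m)=\la ZY_{km},Y_{jm}\ra_{L^2}$, where $j,k\ge|m|$, and put $d=|j-k|$. Reflection symmetry gives $Z_{jk}(-m)=Z_{jk}(m)$.

\begin{lemma}\label{lem:matrix}
For all sufficiently small $\alpha>0$ the following estimates hold, uniformly for $Z$ in bounded subsets of $\Ocal^\nu$:
\begin{itemize}
\item[{\rm (i)}] $|Z_{jk}(m)|\le C\la k\ra^\nu e^{-4\alpha d}$.
\item[{\rm (ii)}] $|Z_{jk}(m+1)-Z_{jk}(m)|\le C(2m+1)\la k\ra^{\nu-2}e^{-4\alpha d}$ if $j,k\ge\max(2m,1)$ and $m\ge0$.
\item[{\rm (iii)}] $|Z_{jk}(0)|\le Ce^{-4\alpha d}$ if $\nu=1$ and the principal symbol of $Z$ vanishes where $\xi_\theta=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $Z=\sum_nZ^{(n)}$, where $Z^{(n)}$ is the component of spin $n$ for the conjugation action of $SO(3)$. The Peter--Weyl coefficients of a function holomorphic in a fixed neighborhood decay exponentially (see \cite{See}). So $Z^{(n)}=O(e^{-5\alpha n})$ in $\Psi^\nu$ for small $\alpha$. By the Clebsch--Gordan rule, $Z^{(n)}$ changes the degree of a harmonic by at most $n$. Hence $Z$ has the same $(j,k)$ entries as $\sum_{n\ge d}Z^{(n)}$, which is $O(e^{-5\alpha d})$. This proves (i), even with the exponent $5\alpha$.

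For (iii), let
$$
\bar Z=\frac1{2\pi}\int_0^{2\pi}e^{-i(j-k)t}e^{itN}Ze^{-itN}\,dt .
$$
It has the same $(j,k)$ entries as $Z$. It is unchanged if $Z$ is replaced by $\sum_{n\ge d}Z^{(n)}$, so it is $O(e^{-5\alpha d})$ in $\Psi^1$. Its principal symbol vanishes where $\xi_\theta=0$, since the geodesic flow preserves $\xi_\theta$. The differential of $\xi_\theta$ does not vanish off the zero section, so we can divide the symbol by $\xi_\theta$. This gives $\bar Z=Z'L_3+Z''$ with $Z''=O(e^{-5\alpha d})$ in $\Psi^0$. Since $L_3Y_{k0}=0$, (iii) follows.

For (ii), let $\hat Z=\sum_i[L_i,[L_i,Z]]$. It is bounded in $\Ocal^\nu$, being a second derivative of $RZR^{-1}$. Put $\gamma_{jm}=(j(j+1)-m(m+1))^{1/2}$ and
$$
w_m=\gamma_{jm}\gamma_{km}\big(Z_{jk}(m+1)-Z_{jk}(m)\big).
$$
The formulas for the raising and lowering operators give
$$
\hat Z_{jk}(m)=w_{m-1}-w_m+\tfrac12\big[(\gamma_{jm}-\gamma_{km})^2+(\gamma_{j,m-1}-\gamma_{k,m-1})^2\big]Z_{jk}(m).
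$$
In the range considered, the bracket is at most $Cd^2$ and $\gamma_{jm}\gamma_{km}\ge cjk$. Sum this identity from $-m$ to $m$, and use $w_{-m-1}=-w_m$. Applying (i) with the exponent $5\alpha$ to $Z$ and $\hat Z$ gives (ii).
\end{proof}

Since $W=O(\Ge)$ in $\Ocal^1$, we have $P\ge N/2$ and
\beq\label{Wbound}
|W_{jk}(m)|\le C\Ge\big(1+m^2/\la j\ra\big)e^{-3\alpha d}.
\eeq
Indeed, \eqref{Wbound} follows from (ii) and (iii) if $j,k\ge2|m|$, and from (i) otherwise.

For a function $f$ on $\Sp$, let $\|f\|_\alpha$ be the norm of $\phi\mapsto f(\sin\phi,0,\cos\phi)$ defined in the introduction. This seminorm is submultiplicative and invariant under complex conjugation. We can write $|\nabla_\p f|^2=\sum g^{ik}L_if\,\overline{L_kf}$, with coefficients analytic in a fixed neighborhood of $\Sp$. We now fix $\alpha$ so small that Lemma \ref{lem:matrix} holds and $\|g^{ik}-\delta_{ik}\|_\alpha\le C\Ge$. Put $\sigma=(1-e^{-\alpha})/8$, so that $\sigma\le\alpha/8$.

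The next lemma shows that this seminorm suppresses large angular momenta.

\begin{lemma}\label{lem:gauss}
We have $\|Y_{jm}\|_\alpha\le Ce^{\alpha j-\sigma m^2/\la j\ra}$. The same bound holds for $\la j\ra^{-1}L_iY_{jm}$.
\end{lemma}

\begin{proof}
Let $j\ge1$ and $d^j_{mm'}(\phi)=\la e^{-i\phi L_2}Y_{jm'},Y_{jm}\ra_{L^2}$. On the circle in question, $Y_{jm}=\sqrt{(2j+1)/4\pi}\;d^j_{m0}(\phi)$. Expanding in eigenvectors of $L_2$ and using the Cauchy--Schwarz inequality, we get
$$
\|d^j_{m0}\|_\alpha\le2\big(d^j_{mm}(i\alpha)\,d^j_{00}(i\alpha)\big)^{1/2}.
$$
By Wigner's formula \cite[Section 4.1]{Edm},
$$
d^j_{mm}(i\alpha)=\cosh^{2j}\tfrac\alpha2\sum_n\binom{j+m}n\binom{j-m}n\tanh^{2n}\tfrac\alpha2
\le\cosh^{2j}\tfrac\alpha2\sum_n\binom jn^2y^{2n},
$$
where $y=(1-m^2/j^2)^{1/2}\tanh\frac\alpha2$. The largest term of the binomial expansion of $(1+y)^j$ is at most $C(1+jy)^{-1/2}(1+y)^j$. Also $((1+y)\cosh\frac\alpha2)^{2j}\le e^{\alpha j-4\sigma m^2/j}$. Treating $|m|\le j/2$ and $|m|>j/2$ separately, we find
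$$
d^j_{mm}(i\alpha)\le Cj^{-1/2}e^{\alpha j-2\sigma m^2/j}.
$$
This proves the first bound. The second follows because $L_iY_{jm}$ is a combination of $Y_{jm}$ and $Y_{j,m\pm1}$ with coefficients at most $\la j\ra$.
\end{proof}

Let $\Wcal$ be the complexification of $\Acal_\alpha$, regarded as a space of functions of $\phi$. The functions $\mathbf e_l=e^{-2\alpha l}\cos2l\phi$ identify it with $\ell^1$. On the ball, the density \eqref{H} of $Y_l=Y_{l0}$ is $F_l=(\p_\phi Y_l)^2-l(l+1)Y_l^2$.

\begin{lemma}\label{lem:ball}
The map $\mathbf e_0\mapsto1$, $\mathbf e_l\mapsto l^{-2}e^{-2\alpha l}F_l$ $(l\ge1)$ extends to an isomorphism of $\Wcal$.
\end{lemma}

\begin{proof}
Let $p_n=4^{-n}\binom{2n}n$, so that $\sum p_nz^n=(1-z)^{-1/2}$. The Fourier expansion of the Legendre polynomial reads
$$
Y_l=y_l\sum_{n=0}^l\frac{p_np_{l-n}}{p_l}\,e^{i(l-2n)\phi}, \qquad y_l=p_l\sqrt{\frac{2l+1}{4\pi}},
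$$
and $y_l$ is bounded above and below. The ratios $p_np_{l-n}/p_l$ lie in $[0,1]$ and tend to $p_n$ as $l\to\infty$. The coefficient of $\cos2l\phi$ in $F_l$ is $t_l=-2l(2l+1)y_l^2$. For fixed $n$, the coefficient of $\cos2(l-n)\phi$ in $F_l/t_l$ tends to $\sum_{i}p_ip_{n-i}=1$. It is always at most $C(n+1)$ in modulus. By dominated convergence,
$$
\Big\|t_l^{-1}e^{-2\alpha l}F_l-\sum_{n=0}^le^{-2\alpha n}\mathbf e_{l-n}\Big\|_\alpha\to0 \quad\text{as } l\to\infty .
$$
So the map with $t_l^{-1}$ in place of $l^{-2}$ is a compact perturbation of $(I-e^{-2\alpha}\mathsf B)^{-1}$, where $\mathsf B$ is the backward shift. It is therefore Fredholm of index zero. Being triangular with unit diagonal, it has dense range, and so it is invertible. Finally, $|t_l|$ is comparable to $l^2$.
\end{proof}

By \eqref{Wbound}, $W$ has norm $O(\Ge)$ in mode $0$. So in this mode the spectrum of $P$ consists of simple eigenvalues $\mu_l=l+\frac12+O(\Ge)$. We now estimate the densities of all eigenfunctions with eigenvalue near $\mu_l$.

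\begin{lemma}\label{lem:density}
Let $l\ge1$ and let $\eta$ be small.
\begin{itemize}
\item[{\rm (i)}] The eigenfunction $\psi$ of $\mu_l$ in mode $0$ satisfies $\|\Hcal_\psi-F_l\|_\alpha\le C\Ge\,l^2e^{2\alpha l}$.
\item[{\rm (ii)}] For any orthonormal family of eigenfunctions in mode $m$ with eigenvalues within $\frac14$ of $l+\frac12$, we have
$\sum_\psi\|\Hcal_\psi\|_\alpha\le Cl^2e^{2\alpha l-\sigma m^2/\la l\ra}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a family as in (ii). Since $P\ge N/2$, it is empty unless $|m|\le2\la l\ra$. Write $\psi=\sum_j\psi_jY_{jm}$, and put $b_j=(\sum_\psi|\psi_j|^2)^{1/2}$. Bessel's inequality gives $b_j\le1$. For $j\ge|m|$ we have $m^2/\la j\ra\le2m^2/l+|j-l|$. So the eigenvalue equation and \eqref{Wbound} give
\beq\label{maxp}
|j-l|\,b_j\le C\Ge\big(1+m^2/l+|j-l|\big)\sum_ke^{-3\alpha|j-k|}b_k .
\eeq

Let $\Delta=1+C_1\Ge(1+m^2/l)$ and $\rho_j=(|j-l|-\Delta)_+$. Choose $C_1$ large and then $\eta$ small. Whenever $\rho_j>0$, \eqref{maxp} then shows that $b_j\le\frac12\sup_ke^{-2\alpha|j-k|}b_k$. Hence the finite number $\sup_je^{2\alpha\min(\rho_j,n)}b_j$ is at most $1$ for every $n$. Thus
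\beq\label{local}
b_j\le e^{-2\alpha(|j-l|-\Delta)} .
\eeq

Put $z_j=(\la j\ra+l)e^{\alpha j-\sigma m^2/\la j\ra}$ and $[\psi]=\sum_jz_j|\psi_j|$. We have $z_j\le Ce^{3\alpha|j-k|/2}z_k$ for $j\ge|m|$, if $k\ge|m|$ or $k=l$. By Lemma \ref{lem:matrix} (i), the operators $J^{-1/2}M^{\pm1/2}-I$ have norm $O(\Ge)$ with respect to $[\,\cdot\,]$. So \eqref{H} and Lemma \ref{lem:gauss} give $\|\Hcal_\psi\|_\alpha\le C[\psi]^2$. By Minkowski's inequality and \eqref{local},
$$
\Big(\sum_\psi[\psi]^2\Big)^{1/2}\le\sum_jz_jb_j\le Cz_le^{2\alpha\Delta}\le Cl\,e^{\alpha l-\sigma m^2/(2\la l\ra)}
$$
for small $\eta$. This proves (ii).

For $m=0$, inserting \eqref{local} into \eqref{maxp} gives $|\psi_j|\le C\Ge e^{-2\alpha|j-l|}$ for $j\ne l$. After adjusting the phase of $\psi$, we get $[f^\pm-Y_l]\le C\Ge\,le^{\alpha l}$. Since $E=(l+\frac12)(1+O(\Ge))$, (i) follows from \eqref{H}.
\end{proof}

Let $\Rcal_l$ be the set of $m\ge1$ such that $P$ has an eigenvalue in mode $m$ within $\Ge l^{-2}$ of $\mu_l$. The modes $m$ and $-m$ have the same eigenvalues. We cannot exclude such near coincidences, but the first term of \eqref{twist} makes them sparse.

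\begin{lemma}\label{lem:sparse}
We have $\ \sup_{l\ge1}\sum_{m\in\Rcal_l}e^{-\sigma m^2/\la l\ra}=o(1)$.
\end{lemma}

\begin{proof}
Fix a large number $l_0$. For $l<l_0$ and small $\eta$, the eigenvalues near $l+\frac12$ are $\mu_{lm}$, one in each mode $|m|\le l$. By \eqref{split} and $\tau=\frac12-\frac1{4E}$,
$$
\mu_{lm}-\mu_l=s\,\frac{6(2l+1)m^2}{(2l-1)(2l+3)}+O_{l_0}(\eta\Ge).
$$
For $m\ne0$ the fraction is at least $2/l$. So $\Rcal_l$ is empty if $\eta$ is small in terms of $l_0$.

Now let $l\ge l_0$. For $0\le m\le l/4$, let $P_m$ be the Hermitian matrix $(P_{jk}(m))$ restricted to $l/2\le j,k\le2l$. By \eqref{twist}, Lemma \ref{lem:matrix} (ii) and Schur's test,
$$
P_{m+1}-P_m=3s(2m+1)N^{-1}+O\big(\Ge(2m+1)(l^{-2}+\eta l^{-1})\big)
$$
in operator norm. If $l_0$ is large and $\eta$ is small, this difference is definite, with the sign of $s$. Its eigenvalues are comparable in modulus to $\Ge(2m+1)/l$. Enumerate the eigenvalues of $P_m$ increasingly as $\nu_j(m)$, $l/2\le j\le2l$. Each $\nu_j(m)$ is then strictly monotone in $m$, and
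\beq\label{steps}
|\nu_j(m+1)-\nu_j(m)|\ge c\Ge/l, \qquad |\nu_j(m)-j-\tfrac12|\le C\Ge(1+m^2/l).
\eeq

Let $m\in\Rcal_l\cup\{0\}$ with $m\le l/4$. Then $\Delta\le l/4$ in \eqref{local}. So truncating the corresponding eigenfunction gives an approximate eigenvector of $P_m$ with error $O(\Ge e^{-cl})$. For large $l_0$ there is thus an index $j(m)$ with
$$
|\nu_{j(m)}(m)-\mu_l|\le2\Ge l^{-2},
$$
and $j(0)=l$. By monotonicity and the first inequality in \eqref{steps}, the map $m\mapsto j(m)$ is injective. In particular $j(m)\ne l$ for $m\ge1$. The second inequality then gives $m^2/l\ge c|j(m)-l|/\Ge$. Consequently,
$$
\sum_{m\in\Rcal_l}e^{-\sigma m^2/\la l\ra}\le2\sum_{n\ge1}e^{-cn/\Ge}+\sum_{m>l/4}e^{-\sigma m^2/\la l\ra}\le o(1)+Ce^{-cl_0}.
$$
Since $l_0$ can be taken arbitrarily large, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Since $P\ge N/2$, there are at most $Cl^2$ eigenvalues of $P$ below $l+2$. So we can choose $r_l\in(0,\Ge l^{-2})$ such that no eigenvalue lies within $c\Ge l^{-4}$ of $\mu_l\pm r_l$. Let $\Ccal_l$ consist of the numbers $\tau=\frac12-\frac1{4\beta\mu}$, where $\mu$ is an eigenvalue with $|\mu-\mu_l|<r_l$. Ellipticity of $P$ gives $\|\psi\|_{H^k}\le C_kl^k$, and hence $\|\nabla u\|_\infty\le Cl^C$. This proves (i).

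The function $I_{\Ccal_l}$ is invariant under the symmetries of $D$, so it is an even $\pi$-periodic function of $\phi$. The cluster consists of one eigenvalue from mode $0$ and of eigenvalues from modes $\pm m$ with $m\in\Rcal_l$. By \eqref{H} and Lemmas \ref{lem:density} and \ref{lem:sparse},
$$
\sup_{l\ge1}\ l^{-2}e^{-2\alpha l}\,\|2\beta\mu_lI_{\Ccal_l}-F_l\|_\alpha=o(1).
$$
The norm of an operator on $\ell^1$ is the supremum of the norms of its columns. So for small $\eta$, Lemma \ref{lem:ball} remains true with $2\beta\mu_lI_{\Ccal_l}$ in place of $F_l$, and the inverse is uniformly bounded. Hence
$$
I_*=c_0+\sum_{l\ge1}c_lI_{\Ccal_l} \quad\text{in }\Wcal, \qquad |c_l|\le Ce^{-2\alpha l}\|I_*\|_\alpha .
$$

It remains to show that $\|I_*\|_\alpha\le C\eta\Ge$. In the modes $m=0,\pm1$, estimate \eqref{Wbound} holds also for complex $h$, with $\|h\|_b$ in place of $\Ge$. So in these modes $W$ is a small bounded perturbation of $N$ for the norm $\sum\la j\ra e^{\alpha j}|\psi_j|$. The eigenvalue near $3/2$ is simple in each mode. It and its eigenfunction therefore depend holomorphically on $h$. In \eqref{H} we may replace $\bar\psi$ by the eigenfunction of the opposite mode, normalized by the bilinear pairing. It follows that $h\mapsto I_*\in\Wcal$ extends to a bounded holomorphic map near $0$.

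By \eqref{ellipsoid}, this map vanishes on the curve of spheroids $h=(1-2t\cos^2\vartheta)^{-1/2}-1$. Thus it vanishes at $0$, and so does its derivative in the direction $\cos^2\vartheta$. Taylor's formula gives
$$
\|I_*\|_\alpha\le C(\Ge\|q\|_b+\Ge^2)\le C\eta\Ge,
$$
which proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:pair}}\label{sec:four}

Both sets have two components and one cavity, so the eigenvalues $\pm\frac12$ have the same multiplicities. Let $\GO$ be the first set, $0<\tau<1$, and $\gamma(r)=1_\GO-\tau$. The eigenspace of $T_\GO$ for $\tau$ is spanned by functions $u(r)Y_{lm}$, where $u$ and $\gamma u'$ are continuous and
\beq\label{radial}
(\gamma r^2u')'=l(l+1)\gamma u .
\eeq
Here $u$ is a multiple of $r^l$ near $0$ and of $r^{-l-1}$ near infinity. There is no nonzero solution for $l=0$.

For $l\ge1$ put $w=\gamma r^2u'$. Then $w$ and $w'/\gamma=l(l+1)u$ are continuous, and $(w'/\gamma)'=l(l+1)w/(\gamma r^2)$. In the variable $\rho=6/r$ this is \eqref{radial} with the coefficient $1/\gamma$. Moreover $w$ is a multiple of $\rho^l$ near $\rho=0$ and of $\rho^{-l-1}$ near infinity. Finally,
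$$
-\frac{\tau(1-\tau)}{\gamma(6/\rho)}=1_{\GO'}(\rho)-\tau,
$$
where $\GO'=\{\rho<1\}\cup\{3<\rho<6\}$ is the second set. So $u\mapsto w$ defines an injection of the eigenspace of $T_\GO$ into that of $T_{\GO'}$. Exchanging the two sets gives an injection in the other direction, and the multiplicities agree. \qed

\section*{Discussion}

Theorem \ref{thm:main} leaves several questions open. Analyticity of $D_h$ is used to suppress the other members of a cluster, and we do not know whether smoothness would suffice. Small eccentricity gives the convexity in Lemma \ref{lem:convex}, and central symmetry makes $I_*$ an even function, as the basis requires. It is natural to ask whether every ellipsoid is determined by its NP spectrum, and whether the same is true of a generic surface in the sense of \cite{AKMP}. In the other direction, the sets of Theorem \ref{thm:pair} are disconnected. We do not know whether two non-similar connected domains in $\R^3$ with $C^\infty$ boundaries can have the same NP spectrum.

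\end{document}
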